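# The Critical Point of the Interacting Bose Gas above the Upper Critical Dimension: Backgrounds and Renormalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the critical point of a weakly repulsive continuum Bose gas in the thermodynamic limit. This is done in dimensions $d\ge5$ and, more generally, for kinetic energy $|q|^\alpha$ in dimensions $d>2\alpha$. The pressure is singular at this point, and the susceptibility and the critical density matrix have mean-field exponents. The critical chemical potential and density agree to first order with Hartree–Fock theory. The proof renormalizes the chemical potential in the loop representation and uses no correlation inequality.

**Contents**

1. One Path in a Background — The Response of the Gas
2. One Path in a Background — Renormalization and Conclusion of the Bootstrap

Appendices: A. The Limiting Behaviour as $\mu\uparrow\mu_c$. B. Localization. C. Free Kernels and Bounds. D. Notation.

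---

In their program on symmetry breaking for bosons, Balaban, Feldman, Knörrer and Trubowitz [1] integrate out the fluctuations around a background. They split the resulting quadratic term into a local part and derivative terms, and absorb the local part into the chemical potential. We apply this idea to a problem that they do not consider, the behaviour of an interacting Bose gas at the transition itself. Above the upper critical dimension one expects a critical point with mean-field exponents. To our knowledge this has not been proved for any homogeneous continuum Bose gas with a nonzero finite range pair interaction.

Fix $0<\alpha\le2$, $d>2\alpha$ and $R>0$. Let $v$ be continuous and radial, with
$$v(0)>0,\qquad 0\le v(x)\le g\,1_{|x|\le R}.$$
A *wall* is a measurable, locally bounded $W:\mathbb R^d\to[0,\infty)$ with $\liminf_{|x|\to\infty}W(x)/|x|>0$. Consider bosons with Hamiltonian
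$$H_N=\sum_{i=1}^N\big[(-\Delta_i)^{\alpha/2}+W(x_i)\big]+\sum_{i<j}v(x_i-x_j).$$
We choose units in which the temperature is one. Let $\gamma_{\mu,W}(x,y)$ be the one-particle density matrix of the grand canonical state at chemical potential $\mu$. With $p_s$ the kernel of $e^{-s(-\Delta)^{\alpha/2}}$, set
$$\gamma^0(x)=\sum_{n\ge1}p_n(x),\qquad \mathcal R(x)=\int_0^\infty p_s(x)\,ds=\text{const}\,|x|^{\alpha-d}.$$
Thus $\gamma^0$ is the density matrix of the critical ideal gas. Constants called $c$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d,\alpha,R$.

**Theorem.** *There is a $g_0=g_0(d,\alpha,R)>0$ such that, for every such $v$ with $g\le g_0$, some $\mu_c\in[0,1)$ has the following properties.*

*(a) For $-1\le\mu\le\mu_c$ the thermodynamic limit $\gamma_\mu$ exists. If $W$ vanishes on the ball of radius $L\ge2$ around $y$, then*
$$|\gamma_{\mu,W}(x,y)-\gamma_\mu(y-x)|\lesssim L^{\alpha-d}.$$
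*Moreover $\gamma_{\mu,W}(x,y)\lesssim\gamma^0(y-x)$ for every wall.*

*(b) For $-1\le\mu<\mu_c$ the function $\gamma_\mu$ is integrable and, uniformly in $\mu$ and $q$,*
$$\hat\gamma_\mu(q)=\frac{1+O(g)}{|q|^\alpha+\mu_c-\mu}+O(1).$$
*If $\alpha=2$, then $\gamma_\mu$ decays exponentially.*

*(c) We have $\gamma_{\mu_c}=(1+O(g))\gamma^0$, and $\gamma_{\mu_c}(x)/\mathcal R(x)$ converges to a constant $1+O(g)$ as $|x|\to\infty$.*

*(d) The density $\rho(\mu)=\gamma_\mu(0)$ is smooth and strictly increasing on $(-1,\mu_c)$. Put $t=\mu_c-\mu$, $\rho_c=\rho(\mu_c)$ and $n=\lceil d/\alpha\rceil-1$. For small $t>0$,*
$$\rho_c-\rho(\mu)\asymp t,\qquad \rho^{(n)}(\mu)\asymp\begin{cases}t^{\,d/\alpha-1-n}&\text{if }d/\alpha\notin\mathbb N,\\ \log(1/t)&\text{if }d/\alpha\in\mathbb N.\end{cases}$$

*(e) The critical values are*
$$\mu_c=\int v(x)\big[\gamma^0(0)+\gamma^0(x)\big]dx+O(g^2),$$
$$\rho_c=\gamma^0(0)+\int v(x)\gamma^0(x)\sum_{j\ge1}j\big[p_j(0)-p_j(x)\big]dx+O\big(g^{1+\alpha/(d+\alpha)}\big).$$

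Taking $W=j\operatorname{dist}(\cdot,\Lambda)$ with $j\to\infty$ extends (a) to Dirichlet cubes $\Lambda$. Hence $\rho$ is the derivative of the pressure, and by (d) the pressure is not analytic at $\mu_c$. For $v=gv_1$ with $v_1$ fixed, (e) shows that repulsion raises the critical density linearly in $g$. This is the sign given by the Hartree–Fock calculation of [8].

The theorem covers the usual gas in every dimension $d\ge5$, and the three dimensional gas with linear dispersion. It does not cover $d=3$, $\alpha=2$, and it makes no assertion about $\mu>\mu_c$.

Earlier results for the fully interacting gas stay away from the critical point. Seiringer and Ueltschi [14], and recently Nam, Nguyen, Stuhl and Suhov [11], bound the critical temperature from above. Condensation is known for hard core lattice bosons at half filling [7], and the preprint [12] obtains it for dilute hard spheres at some positive temperature. In [1, Appendix A], the lattice analogue of the first formula in (e) is proposed for $d=3$.

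The closest work is that of Bolthausen, König and Mukherjee [3]. They treat $d\ge5$ by the lace expansion [5], but keep only the interaction of each Feynman loop with itself. For classical lattice $|\varphi|^4$ fields, Sakai [13] and Brydges, Helmuth and Holmes [4] handle the full interaction by using Griffiths type inequalities. The method of [6] likewise assumes monotonicity and differential inequalities. No such inequalities are available for the Bose gas. The difficulty is that an obstacle expels nearby particles, which makes its neighbourhood attractive to other paths.

Our proof has two main steps:

- a Hardy inequality showing that this attraction is dominated by the obstacle that causes it, whatever the obstacle is, and
- a renormalization of the chemical potential that is valid in all backgrounds simultaneously.

They occupy Sections 1 and 2. Parts (d) and (e) are derived in Appendix A. Appendix B contains our version of the localization in [1, Appendix B], and Appendix C collects estimates on free kernels.

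Several ingredients come from elsewhere. The bootstrap scheme is standard in lace expansions, and background dependent Green functions appear in [4]. Cancelling the subtracted self energy against the free Green function follows Bolthausen, van der Hofstad and Kozma [2]. The recursion for densities in modified backgrounds is related to those of Weitz [15] and Michelen and Perkins [10].

## 1. One Path in a Background — The Response of the Gas

This section estimates how the gas reacts to an external potential. Throughout, $|\mu|\le1$ and $g$ is small.

Let $\mathbb X=\mathbb R^d\times(\mathbb R/\mathbb Z)$. Its points $X,Y,Z$ have spatial parts $x,y,z$. A path $\omega$ has a starting time $t_0$, a length $|\omega|$ and positions $\omega_s$, $0\le s\le|\omega|$. It visits the points $Z_s=(\omega_s,t_0+s)$. We write $\omega^s$ for its initial piece of length $s$ and $\omega^+\in\mathbb X$ for its end point.

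Let $\mathsf P_{XY}$ be the sum of the bridge measures of mass $p_\ell(y-x)$, over all lengths $\ell>0$ compatible with the times of $X$ and $Y$. The smallest such $\ell$ lies in $(0,1]$ and is called the *lag*. Put $\mathsf P_X=\int dY\,\mathsf P_{XY}$. By the Markov property, cutting a path at $s$ turns $\mathsf P_{XY}(d\omega)\,ds$ into $\mathsf P_X(d\omega_1)\,\mathsf P_{\omega_1^+Y}(d\omega_2)$.

A *background* is a measurable, locally bounded $U:\mathbb X\to[0,\infty)$. It is *confining* if it dominates a wall. The free kernels are
$$C^U_\theta(X,Y)=\int\mathsf P_{XY}(d\omega)\,e^{-\theta|\omega|-\int_0^{|\omega|}U(Z_s)ds},$$
where vanishing indices are omitted. Let $S_\varepsilon$ be the contribution to $C$ from lengths at most $\varepsilon$, and let $S=S_1$.

Products of kernels denote composition, and backgrounds act by multiplication. A measure or density written on the left is integrated against what follows. For example,
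$$C_\theta-C^U_\theta=C_\theta UC_\theta^U=C_\theta^UUC_\theta. \tag{1.1}$$

Let $\nu_y$ be the uniform probability density on $\{|z-y|<1\}\times\mathbb R/\mathbb Z$. For a signed measure $m$, let $|m|_y$ be its total variation on that set. Define
$$h_y=C\nu_y=\nu_yC,\qquad h_y(Z)=h(z-y)\asymp\langle z-y\rangle^{\alpha-d},\qquad\langle x\rangle=1+|x|.$$
A nonnegative function on $\mathbb R^d$ is *tame* if its values at points at most one apart are comparable. By Lemma C.1.a, $C$ may be replaced by $ch$ when it is integrated against a tame function, even at fixed time.

**Definition 1.1 (Path Weights).** A path generates the background
$$v_\omega(y,\tau)=\sum_{0\le s<|\omega|,\ t_0+s\equiv\tau}v(y-\omega_s).$$
Let $\mathsf L(d\omega)=\int dx\,|\omega|^{-1}\mathsf P_{(x,0)(x,0)}(d\omega)$. For confining $U$ set
$$\Xi(U)=\sum_{j\ge0}\frac1{j!}\int\mathsf L^{\otimes j}\exp\Big\{\mu N-\int_0^1\Big[\sum_{x\in\mathcal N_\tau}U(x,\tau)+\sum_{\{x,x'\}\subset\mathcal N_\tau}v(x-x')\Big]d\tau\Big\}.$$
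Here $N$ is the total length of the $j$ loops, and $\mathcal N_\tau$ lists the $N$ positions they occupy at time $\tau$. Further set
$$F(\omega|U)=\exp\Big\{\mu|\omega|-\int_0^{|\omega|}(U+v_{\omega^s})(Z_s)\,ds\Big\}\frac{\Xi(U+v_\omega)}{\Xi(U)},$$
$$G_U(X,Y)=\int\mathsf P_{XY}(d\omega)F(\omega|U),\qquad\rho_U(X)=G_U(X,X),\qquad\kappa_U=U+v*\rho_U-\mu.$$
Convolution with $v$ is taken in space only.

Ginibre's representation [9] states that $\Xi(W)$ is the partition function and that $\gamma_{\mu,W}(x,y)=G_W((x,0),(y,0))$. It combines the Feynman–Kac formula with the cycle decomposition of permutations, so it holds for every $\alpha$.

**Lemma 1.2.** *Fix a wall $W_0$ and let $U\ge W_0$.*

*(a) For each $j\ge0$, $e^{|\omega|}|\partial_\mu^jF(\omega|U)|$ and $|\partial^j_\mu\rho_U|$ are bounded, uniformly in $U$, $\omega$ and $\mu$. The bounds may depend on $v$ and $W_0$.*

*(b) We have*
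$$F(\omega|U)=\exp\Big\{-\int_0^{|\omega|}\kappa_{U+v_{\omega^s}}(Z_s)\,ds\Big\}. \tag{1.2}$$

*Proof.* (a) For each $b>0$, any $N$ points obey
$$\tfrac12\sum_i W_0(x_i)+\sum_{i<j}v(x_i-x_j)\ge bN-\text{const}.$$
Indeed, $W_0\ge2b$ outside a ball, and the ball splits into finitely many cells in which every pair contributes at least $v(0)/2$. Also, $\exp\{-(-\Delta)^{\alpha/2}-W_0/2\}$ is trace class. So the coefficient of $e^{\mu N}$ in $\Xi(U)$ decays faster than any exponential, uniformly in $U$, while $\Xi(U)\ge1$. A path occupies at least $\lfloor|\omega|\rfloor$ positions at every time. The same inequality therefore controls the exponential factor in $F$.

(b) The $s$ derivative of $-\log\Xi(U+v_{\omega^s})$ is the expectation of $\sum_{x\in\mathcal N_{t_0+s}}v(\omega_s-x)$. The loop measure is invariant under time shifts, so the loop through $x$ may be rooted at $x$. This shows that the points $x$ have intensity $\rho_{U+v_{\omega^s}}(\cdot,t_0+s)$. ∎

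By (1.2), a concatenation has weight $F(\omega_1|U)F(\omega_2|U+v_{\omega_1})$. Changing the background at an intermediate point of the path, and differentiating with respect to that point, gives the Duhamel formula
$$(G_{W+U}-G_W)(X,Y)=-\int\mathsf P_X(d\omega)F(\omega|W+U)\,\big(\kappa_{W+U+v_\omega}-\kappa_{W+v_\omega}\big)(\omega^+)\,G_{W+v_\omega}(\omega^+,Y). \tag{1.3}$$
From here on $W$ may also be time dependent.

**Definition 1.3 (Sources).** Given $U$ and $X$, put $u=G_U(X,\cdot)$ and
$$k(Z)=\int\mathsf P_{XZ}(d\omega)F(\omega|U)\big(\kappa_{U+v_\omega}(Z)+\mu\big),\qquad\sigma=\delta_X+(\mu u-k)\,dZ.$$
Note that $k\ge uU$. We say that $\mathsf H(a)$ holds at $\mu$ if
$$(|\sigma|+uU)\,h_y\le a\,h(x-y)\qquad\text{for all confining }U\text{ and all }X,y.$$
Let $K=K(\mu)\in[1,\infty]$ be the least constant such that $uh_y\le Kh(x-y)$ for the same $U,X,y$.

Differentiate $F(\omega^s|U)e^{-\theta(|\omega|-s)}$ in $s$ and integrate over paths. This gives, pointwise,
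$$u=(\sigma+\theta u)C_\theta\qquad(\theta\ge0). \tag{1.4}$$
In particular
$$\sigma h_y=u\nu_y\ge0. \tag{1.5}$$

*For the rest of this section we assume $\mathsf H(5)$.*

**Lemma 1.4 (Pointwise Bounds).** *Let $U$ be confining.*

*(a) $u+(|\sigma|+uU)C\lesssim C(X,\cdot)$.*

*(b) The functions $u_j(Y)=\frac1{j!}\int\mathsf P_{XY}(d\omega)\,|\omega|^jF(\omega|U)$ obey*
$$u_jh_y\le K^{j+1}h(x-y),\qquad u_j\le c^{j+1}C^{*(j+1)}(X,\cdot),\qquad u_j\le c^{j+1}K^jC(X,\cdot).$$

*Proof.* (a) Let $\zeta$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between. Differentiate $F(\omega^s|U)e^{\mu(|\omega|-s)}\zeta(|\omega|-s)$ in $s$ and integrate over paths. We obtain
$$(u+kS)(Y)\lesssim C(X,Y)+\int u(Z)\langle z-y\rangle^{-d-\alpha}dZ.$$
By (1.5), $u\nu_z\le5h(x-z)$. So the right hand side is $\lesssim C(X,Y)$, by Lemmas C.1.a and C.2.

Next, $|\sigma|+uU\le\delta_X+u+2k$ and $CS\le C$. Hence $(|\sigma|+uU)S\lesssim C$. Since $C-S\lesssim h$, the remaining part is bounded by $\mathsf H(5)$.

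(b) Cutting the path gives
$$u_j=\frac1{(j-1)!}\int\mathsf P_X(d\omega)|\omega|^{j-1}F(\omega|U)\,G_{U+v_\omega}(\omega^+,\cdot).$$
Thus $u_jh_y\le Ku_{j-1}h_y$ and $u_j\lesssim u_{j-1}C\lesssim u_{j-1}S+K^jC$. The three bounds follow by induction. ∎

For any background $U$, we measure the depletion that it causes in the *free* gas by
$$D=D^U=C-C^U,\qquad w(Z)=(D\nu_z)(Z),\qquad\bar w(z)=\nu_zD\nu_z.$$

**Lemma 1.5 (Free Depletion).**

*(a) The function $\bar w$ is tame, and*
$$\bar w(z)\lesssim w(Z),\qquad (D\nu_y)(X)\lesssim D(X,Y),\qquad\bar w(z)\le\int U(Y)h(y-z)^2dY.$$

*(b) At each fixed time, $\int_{|z'-z|\le R}D(Z',Z')\,dz'\lesssim\bar w(z)$.*

*Proof.* (a) Since $D=CUC^U$, an inequality $mC\lesssim m'C$ between positive measures implies $mD\lesssim m'D$. Since $D=C^UUC$, the same holds on the right. Apply this to $h\lesssim C$ and to the tameness of $h$. The last bound is $D\le CUC$.

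(b) Call the fixed time $\tau$. Split $U=U_1+U_2$, with $U_1$ supported at times in $(\tau,\tau+\frac12]$ and $U_2$ at the other times. Then $D\le D^{U_1}+D^{U_2}$ and $D^{U_i}\le D$.

From any $Y$ with $U_1(Y)\neq0$, the lag to $Z'$ is at least $\frac12$. So $C(Y,Z')\lesssim h_z(Y)$, and therefore $D^{U_1}(Z',Z')\lesssim(D\nu_z)(Z')$. Now integrate over $z'$, using $D=CUC^U$ and $\int_{|z'-z|\le R}C(Z',\cdot)\,dz'\lesssim\nu_zC$. For $U_2$, exchange the roles of the two arguments. ∎

The next lemma replaces the missing correlation inequality.

**Lemma 1.6 (Hardy Inequality).** *Let $W$ be confining and $U\le W$. Form $D$ and $w$ with $U$.*

*(a) $G_WUC\lesssim D$.*

*(b) $\displaystyle\int G_W(X,Z)\,w(Z)\,h(z-y)\,dZ\lesssim(D\nu_y)(X)$.*

*Proof.* (a) By (1.1) and Lemma 1.4.a,
$$G_WUC=(G_W+G_WUC)\,UC^U\lesssim CUC^U=D.$$

(b) Let $u$ and $\sigma$ belong to $W$ and $X$. For a background $V$, put $P^V_\theta=C^V_\theta Vh_y$. This function decreases with $\theta$. Since $h_y=C_\theta(\nu_y+\theta h_y)$, (1.1) gives
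$$P_\theta^V=(C_\theta-C_\theta^V)(\nu_y+\theta h_y)=C_\theta V(h_y-P^V_\theta). \tag{1.6}$$
So $P_\theta^V$ increases with $V$ and is at most $h_y$. Also $P^U_0=D\nu_y$.

We have $w(Z)=\int C^U(Z,Z')U(Z')h(z'-z)\,dZ'$. Apply (C.1) to $h(z'-z)h(z-y)$, and then use
$$h(z'-z)\lesssim\sum_{r=1,2,4,\dots}r^{\alpha-d}1_{|z'-z|\le r}.$$
Writing $V_r$ for the restriction of $U$ to $|z'-z|\le r$, and using $C^U\le C^{V_r}$, we get
$$w(Z)h(z-y)\lesssim h(z-y)P_0^U(Z)+\sum_rr^{\alpha-d}P_0^{V_r}(Z). \tag{1.7}$$
The first term integrates against $u$ to at most $cP_0^U(X)$. This follows from $u\lesssim C$, $P_0^U=CUC^U\nu_y$ and (C.3).

For the other terms take $\theta=r^{-\alpha}$. By Lemma C.1.b and (1.6),
$$P_0^{V_r}(Z)\lesssim\big[C_\theta V_r(h_y-P_0^{V_r})\big](Z)\le P_\theta^{V_r}(Z)\le P^U_\theta(Z).$$
By (1.4), $\theta uC_\theta\le u+|\sigma|C_\theta$. Applying this to $U(h_y-P_\theta^U)$ yields
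$$\theta\,uP^U_\theta\le uUh_y+|\sigma|P_0^U\lesssim P_0^U(X).$$
The last step uses part (a) and $|\sigma|C\lesssim C$. The sum in (1.7) thus contributes at most $c\sum_rr^{2\alpha-d}P^U_0(X)$. It converges because $d>2\alpha$. ∎

**Proposition 1.7 (Response).** *Let $W_L=(|x|-L)_+$. For every background $U$, the limits of $\rho_{U+W_L}$, $F(\cdot|U+W_L)$ and $G_{U+W_L}$ exist as $L\to\infty$. They extend $\rho_U$, $F(\cdot|U)$ and $G_U$ to all backgrounds, covariantly under translations and rotations. Equations (1.2) and (1.3), and the bound $G_U\lesssim C$, remain valid. For all backgrounds $W$ and $U$,*
$$|\kappa_{W+U}-\kappa_W-U|\lesssim g\,\bar w, \tag{1.8}$$
$$|G_{W+U}-G_W|(X,Y)\lesssim D(X,Y)+g\,\bar w(y)\,C(X,Y). \tag{1.9}$$

*Proof.* Fix $U$. Suppose that $v*|\rho_{W+U}-\rho_W|\le b\bar w+b'$ for all confining $W$. By Lemma 1.4.a this holds with $(b,b')=(0,cg)$.

Insert this bound in (1.3). In the term containing $\bar w$, use
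$$C(Z,Y)\lesssim h(z-y)+S(Z,Y)1_{|z-y|\le1}.$$
Lemmas 1.5.a and 1.6 then give
$$|G_{W+U}-G_W|(X,Y)\lesssim(1+b)D(X,Y)+b\,\bar w(y)C(X,Y)+b'C^{*2}(X,Y). \tag{1.10}$$
For $Y=X$ this is $\lesssim(1+b)D(X,X)+b'$. By Lemma 1.5.b, we may replace $(b,b')$ by $(cg(1+b),cgb')$. Iteration gives $b\lesssim g$ and $b'=0$. This proves (1.8) and (1.9) for confining $W$.

Suppose that $U$ vanishes within distance $L\ge2$ of $y$. The measure $C^U(X,\cdot)U$ has mass at most one, so
$$D(X,Y)+\bar w(y)\lesssim L^{\alpha-d}. \tag{1.11}$$
It follows that $\rho_{U+W_L}$ is Cauchy for every background $U$. By (1.2) the weights converge too. Define $G_U$ as the integral of the limiting weight. Fatou's lemma gives $G_U\lesssim C$, and (1.8) passes to the limit.

The derivation of (1.10) now applies whenever $W+U$ is confining. In particular $G_{W+W_L}\to G_W$, and so (1.9) holds in general. By (1.11) the limits do not depend on the choice of receding walls. This gives covariance. ∎

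## 2. One Path in a Background — Renormalization and Conclusion of the Bootstrap

Section 1 took $\mathsf H(5)$ as an input. We now show that, as long as $K<\infty$, it implies $\mathsf H(4)$. To do so we

- remove the dependence of a path on its own past, and
- move the local part of the resulting self energy into the chemical potential.

Write $G=G_0(0,\cdot)$. Convolutions of measures are taken on $\mathbb X$. The Fourier variables are $(q,j)\in\mathbb R^d\times\mathbb Z$, and $\mathcal L=|q|^\alpha+2\pi ij$. Thus $\hat C_\theta=(\theta+\mathcal L)^{-1}$. We abbreviate $f_\eta(y)=\langle y\rangle^{-d-\eta}$, with the $\eta>0$ of Lemma B.1.

**Lemma 2.1 (Removal of the Past).** *Assume $\mathsf H(5)$. For each path $\omega$, ending at the position $z$, there is a signed measure $\pi_\omega$ such that, as measures,*
$$G_{v_\omega}(\omega^+,\cdot)=(\delta_{\omega^+}+\pi_\omega)*G,\qquad|\pi_\omega|_y\lesssim g\int_0^{|\omega|}h(y-z)\,h(y-\omega_r)^2\,dr. \tag{2.1}$$
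*The measure $\pi_\omega+G_{v_\omega}(\omega^+,Y)v_\omega(Y)\,dY$ obeys the same bound with $g^2$ in place of $g$.*

*Proof.* Define
$$\mathcal T(\omega,d\omega')=-\mathsf P_{\omega^+}(d\omega')\,F(\omega'|v_\omega)\,\big(\kappa_{v_\omega+v_{\omega'}}-\kappa_{v_{\omega'}}\big)(\omega'^+).$$
Then (1.3) reads
$$G_{v_\omega}(\omega^+,\cdot)=G_0(\omega^+,\cdot)+\int\mathcal T(\omega,d\omega')\,G_{v_{\omega'}}(\omega'^+,\cdot). \tag{2.2}$$
By (1.8) and Lemma 1.5.a, the difference of rates at $Z'$ equals
$$v_\omega(Z')+O\Big(g^2\int_0^{|\omega|}h(z'-\omega_r)^2dr\Big). \tag{2.3}$$
We have $v\lesssim gh^2$. Moreover, integrating over the time of $Z'$ turns the sum defining $v_\omega$ into an integral over $r$.

We claim that the end point distribution of $|\mathcal T|^n(\omega,\cdot)$ has mass near $y$ at most
$$(cg)^n\int_0^{|\omega|} h(y-z)h(y-\omega_r)^2dr.$$
For $n=1$ this follows from $G_{v_\omega}\lesssim C$. For the inductive step, cut $\omega'$ at its marked position $x'$ and bound both pieces by $cC$. What is then needed is
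$$\iint h(x'-z)\,h(z'-x')\,h(z'-\omega_r)^2\,h(y-z')\,h(y-x')^2\,dx'dz'\lesssim h(y-z)h(y-\omega_r)^2.$$
To see this, integrate over $x'$ with (C.2), and then use $h^2*h^2\lesssim h^2$.

Now iterate (2.2). Tested against $\nu_y$, the remainder tends to zero by the claim and (C.2). Let $\pi_\omega$ be the sum over $n\ge1$ of the end point distributions of $\mathcal T^n(\omega,\cdot)$. The last assertion follows from (2.3). ∎

**Lemma 2.2 (Renormalization of the Chemical Potential).** *Assume $\mathsf H(5)$ and $K<\infty$. There are rotation invariant signed measures $\Pi$ and $E$, with $|\Pi|_y\lesssim gh(y)^3$ and $|E|_y\lesssim gf_\eta(y)$, such that*
$$\hat G=\frac1{\lambda+\mathcal L(1-\hat E)},\qquad\lambda=\rho\int v-\Pi(\mathbb X)-\mu=\Big(\int G\Big)^{-1}>0. \tag{2.4}$$
*In particular $\mu\le cg$.*

*Proof.* Let $y\to\infty$ in the definition of $K$ and use Fatou's lemma twice. This gives $\int G\le K$.

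Let $\mathbb E$ be the expectation over free paths of length $\varepsilon<1$ starting at $0$. Such paths have no direct self interaction. By (2.3), $F(\omega|0)=e^{-\varepsilon\kappa_0}+O(\varepsilon^2)$, where $\kappa_0=\rho\int v-\mu$. Put $\Pi_\varepsilon=\varepsilon^{-1}\mathbb E[F(\omega|0)\pi_\omega]$. Cutting at $\varepsilon$ and using (2.1) gives, for each fixed $(q,j)$,
$$\hat G=\varepsilon+\big(e^{-\varepsilon(\kappa_0+\mathcal L)}+\varepsilon\hat\Pi_\varepsilon\big)\hat G+o(\varepsilon).$$
As $\varepsilon\to0$, the bound on $|\Pi_\varepsilon|_y$ supplied by (2.1) converges to $cgh(y)^3$, both pointwise and in $L^1(dy)$. So a subsequence of $\Pi_\varepsilon$ converges weakly. Its limit $\Pi$ has the stated bound and obeys $(\kappa_0+\mathcal L-\hat\Pi)\hat G=1$. Lemma B.1 writes $\hat\Pi=\Pi(\mathbb X)+\mathcal L\hat E$. ∎

The number $-\lambda$ is the renormalized chemical potential. It was computed without a background, but the same value serves in every background.

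**Lemma 2.3 (Improvement).** *If $\mathsf H(5)$ holds and $K<\infty$, then $\mathsf H(4)$ holds and $K\le\max\{1,2/\lambda\}$.*

*Proof.* Let $U$ be confining. Combine (1.3), for $W=0$, with (2.1). With $\Delta_\omega=(\kappa_{U+v_\omega}-\kappa_{v_\omega})(\omega^+)$, we get
$$u=(\delta_X-uU+e)*G,\qquad e=-\int\mathsf P_X(d\omega)F(\omega|U)\Big[\big(\Delta_\omega-U(\omega^+)\big)\delta_{\omega^+}+\Delta_\omega\pi_\omega\Big]. \tag{2.5}$$
By (1.8), (2.1) and (C.2),
$$|e|h_y\lesssim g\int uwh_y+g\int\mathsf P_X(d\omega)F(\omega|U)\,(U+w)(\omega^+)\int_0^{|\omega|}h(z-\omega_r)h(\omega_r-y)\,dr,$$
where $z$ is the final position of $\omega$.

Cut the path in the last term at $r$. The second piece moves in a confining background that dominates $U$. By Lemma 1.6, applied with $\omega_r$ in place of $y$, it integrates to at most $cw(Z_r)$. So the last term is bounded by a multiple of the first. A second application of Lemma 1.6.b gives
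$$|e|h_y\lesssim g\,(D\nu_y)(X)\le g\,h(x-y).$$

All the measures in (2.5) are finite, and (1.4) gives $\hat\sigma=\mathcal L\hat u$. By (2.4), equation (2.5) is therefore equivalent to
$$\sigma=\delta_X-u(U+\lambda)+e+E*\sigma. \tag{2.6}$$
By $\mathsf H(5)$ and $f_\eta*h\lesssim h$, we have $|E*\sigma|h_y\lesssim gh(x-y)$. Now test (2.6) against $h_y$ and use the positivity (1.5). This yields
$$u(U+\lambda)h_y\le(1+cg)\,h(x-y),$$
which bounds $K$. Inserting this inequality back into (2.6) gives $(|\sigma|+uU)h_y\le(3+cg)h(x-y)$. ∎

**Lemma 2.4 (Continuation).** *Suppose that $\mathsf H(4)$ holds at $\mu_0$ and $K=K(\mu_0)<\infty$. Let $\varepsilon=c_0K^{-2}$, with $c_0>0$ small enough. Then $\mathsf H(4)$ holds and $K(\mu)<\infty$ for all $\mu\in[\mu_0,\mu_0+\varepsilon]$.*

*Proof.* Superscripts indicate the chemical potential. Fix a wall $W_0$ and set
$$\Theta(\mu)=\sup_{U\ge W_0}\big\|v*(\rho_U^\mu-\rho_U^{\mu_0})\big\|_\infty.$$
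This function is continuous, by Lemma 1.2.a, and it vanishes at $\mu_0$. If $\Theta(\mu)\le\varepsilon$, then (1.2) gives
$$|F^\mu-F^{\mu_0}|\le(e^{2\varepsilon|\omega|}-1)F^{\mu_0}. \tag{2.7}$$
By Lemma 1.4.b,
$$|\rho^\mu_U-\rho_U^{\mu_0}|(X)\le\sum_{j\ge1}(2\varepsilon)^ju_j(X)\lesssim\varepsilon+\varepsilon^2K^2\lesssim\varepsilon.$$
Hence $\Theta(\mu)\le cg\varepsilon\le\varepsilon/2$. By continuity, $\Theta\le\varepsilon$ on the whole interval. This is true for every $W_0$.

At $\mu_0$ we have $kh_y\le(|\sigma|+\delta_X+u)h_y\le6Kh(x-y)$. Inserting $|\omega|^j/j!$ into the integral defining $k$ costs at most a factor $K^j$, by cutting as in Lemma 1.4.b. So (2.7) and $\Theta\le\varepsilon$ imply
$$\big(|k^\mu-k^{\mu_0}|+(1+U)|u^\mu-u^{\mu_0}|+\varepsilon u^{\mu_0}\big)h_y\lesssim\varepsilon K^2h(x-y).$$
For small $c_0$ this gives $\mathsf H(5)$ and $K(\mu)<\infty$. Now apply Lemma 2.3. ∎

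### Completion of the Proof of Parts (a)–(c) of the Theorem

For $-1\le\mu<0$, (1.5) gives $(|\mu|u+k)h_y\le h(x-y)$. So $\mathsf H(3)$ holds and $K\le1/|\mu|$. Let $\mu_c$ be the supremum of those $\mu\le1$ for which $\mathsf H(4)$ and $K<\infty$ hold throughout $[-1,\mu]$.

By Lemma 2.2, $0\le\mu_c\lesssim g$. By Lemma 2.4, $K\to\infty$ as $\mu\uparrow\mu_c$. Lemma 2.3 then shows that $\lambda\to0$.

For a fixed confining $U$, the functions $u$ and $k$ depend continuously on $\mu$, by Lemma 1.2.a. By Fatou's lemma, $\mathsf H(4)$ also holds at $\mu_c$. Part (a) is now Proposition 1.7 together with (1.11).

(b) Lowering $\mu$ by $\varepsilon$ is the same as adding the constant background $\varepsilon$, for which $\bar w\lesssim\varepsilon$. By (1.8),
$$F^{\mu-\varepsilon}(\omega|U)=F^\mu(\omega|U)\,e^{-(1+O(g))\varepsilon|\omega|}. \tag{2.8}$$

Use (2.5) with $U=\varepsilon$, so that $u=G^{\mu-\varepsilon}$. By (2.1) and $h*h^2\lesssim h$, the total variation of $\pi_\omega$ is $\lesssim g\int h(z-\omega_r)\,dr$. Cutting at $r$ and using $h\in L^2$, we find that $e$ has total variation $\lesssim g\varepsilon\int u$. Taking total masses in (2.5) gives $\lambda(\mu-\varepsilon)-\lambda(\mu)=(1+O(g))\varepsilon$. Therefore
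$$\lambda(\mu)=(1+O(g))(\mu_c-\mu). \tag{2.9}$$

From now on $k$ and $\sigma$ refer to $U=0$ and $X=0$. In the term $v_\omega(Z)$ of $k$, cut the path at each point whose distance in length from the end is a positive integer. The second piece has lag one, so its weight is bounded. This gives
$$k\lesssim gC(0,\cdot),\qquad \int k\lesssim g\int G. \tag{2.10}$$
Hence (1.4) remains valid for $\theta>0$. For $\mu<\mu_c$, it combines with (2.4) to give
$$\sigma=M*(\delta_0-\lambda G),\qquad M=\sum_{n\ge0}E^{*n},\qquad|M-\delta_0-E|_y\lesssim g^2f_\eta(y). \tag{2.11}$$
In particular $\sigma+\lambda G$ has bounded total variation.

Apply (1.4) with $\theta=\lambda$. It shows that $\gamma_\mu$ is integrable. With $a=\lambda+|q|^\alpha$, the spatial Fourier transform of $C_\lambda$ at lag $\tau$ is $e^{-\tau a}/(1-e^{-a})$. This differs from its mean value $1/a$ by at most one. Thus $\hat\gamma_\mu(q)=\hat G(q,0)+O(1)$, and the formula in (b) follows from (2.4) and (2.9).

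Let $\alpha=2$. By the last bound of Lemma 1.4.b, paths longer than $|x|/4$ contribute $\lesssim e^{-|x|/(cK)}$ to $\gamma_\mu(x)$. Shorter paths contribute at most $\sum_{j\le|x|/4}e^jp_j(x)\lesssim e^{-3|x|/4}$.

(c) Let $\mu\uparrow\mu_c$. By (1.8), (2.8) and (2.10), $\sigma^\mu$ converges to $\sigma^{\mu_c}$ in total variation on bounded sets. Also $|\lambda M*G|_y\lesssim\lambda h(y)\to0$. By (2.10) and (2.11), $\sigma^{\mu_c}=\delta_0+m$ with a density $m$ that obeys
$$|m(Z)|\lesssim gC(0,Z),\qquad|m|_y\lesssim gf_\eta(y).$$
Since $C^{*2}$ is finite, we may let $\theta\to0$ in (1.4). This gives the pointwise identity
$$G^{\mu_c}=C(0,\cdot)+mS_\varepsilon+m(C-S_\varepsilon),\qquad|mS_\varepsilon|\lesssim g\varepsilon\,C(0,\cdot). \tag{2.12}$$
Taking $\varepsilon=1$ yields
$$G^{\mu_c}=(1+O(g))\,C(0,\cdot). \tag{2.13}$$

For fixed $\varepsilon$, the kernel $C-S_\varepsilon$ is $\lesssim\varepsilon^{-d/\alpha}h$. It is asymptotic to $\mathcal R$, uniformly in time, by Lemma C.1.d. Evaluate $m(C-S_\varepsilon)$ at $(x,0)$ and divide by $\mathcal R(x)$. The region $|z|\le|x|/2$ contributes $\int m+o(1)$, by dominated convergence. Its complement contributes $O(\varepsilon^{-d/\alpha}|x|^{-\eta})$. Letting first $|x|\to\infty$ and then $\varepsilon\to0$, we get $\gamma_{\mu_c}(x)/\mathcal R(x)\to1+\int m$. ∎

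## A. The Limiting Behaviour as $\mu\uparrow\mu_c$

Let $n$ and $t$ be as in part (d). Then $n\ge2$ and $n\alpha<d\le(n+1)\alpha$. Put
$$\xi=t^{-1/\alpha},\qquad B(t)=\int_1^\xi r^{(n+1)\alpha-d-1}dr,\qquad \ell_j(U,X)=\int\mathsf P_{XX}(d\omega)|\omega|^jF(\omega|U).$$
The singularity of the density comes from long loops.

**Lemma A.1 (Moments of the Loop Length).** *For confining $U$ and $j<n$ we have $\ell_j(U,X)\lesssim1$. For small $t>0$,*
$$\ell_n(U,X)\lesssim B(t),\qquad\ell_n(0,0)\gtrsim B(t).$$

*Proof.* The first bound follows from Lemmas 1.4.b and C.1.c.

Cutting gives $\ell_n\lesssim\int u(Z)C^{*n}(Z,X)\,dZ$. For $|z-x|\le\xi$ use $u\lesssim C$. For the rest use $\int u\le K\lesssim1/t$. This gives $\ell_n\lesssim1+B(t)+t^{-1}\xi^{n\alpha-d}\lesssim B(t)$.

For the lower bound, apply (1.9) with the constant background $t$. For $|z|\ge1$ it gives $|G^\mu-G^{\mu_c}|(Z)\lesssim t|z|^\alpha h(z)$. By (2.13), there is thus a $c_1>0$ such that $G^\mu\gtrsim h$ on $1\le|z|\le2c_1\xi$.

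Let $\omega$ run from $0$ to $Z$, with $|z|\ge4$. By (1.9) and $D^{v_\omega}\le Cv_\omega C$,
$$|G_{v_\omega}(Z,0)-G_0(Z,0)|\lesssim g\int_0^{|\omega|}\big[h(z-\omega_s)h(\omega_s)+h(z)h(\omega_s)^2\big]ds.$$
Here we used that no point is within distance one of both $0$ and $z$, so that at most one factor $C$ is singular. Integrated against $\mathsf P_{0Z}(d\omega)F(\omega|0)$, the right hand side is $\lesssim gh(z)^2$, by (C.2).

Let $T_r$ be the time that a loop spends in $r\le|z|<2r$. For $4\le r\le c_1\xi$ we conclude that
$$\int\mathsf P_{00}(d\omega)F(\omega|0)\,T_r=\int_{r\le|z|<2r}dZ\int\mathsf P_{0Z}(d\omega)F(\omega|0)\,G_{v_\omega}(Z,0)\gtrsim r^{2\alpha-d}.$$

Open paths from $0$ of length at most $T$ have total weight $\lesssim T$. For $T\le2$ this follows from $F\le e^{|\omega|}$. For $T>2$ it follows from (2.8) and (2.9) with $\varepsilon=1/T$. So loops of length at most $c_2r^\alpha$ contribute $\lesssim c_2r^{2\alpha-d}$ to the last integral. For small $c_2$ they can be discarded. Finally, sum over dyadic $r$, using $|\omega|^n\ge|\omega|^{n-1}\sum_rT_r$. ∎

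*Proof of part (d).* Strict monotonicity follows from (2.8). So does $\rho_c-\rho\asymp t$: use $\ell_1\lesssim1$ for the upper bound, and the loops of length one for the lower bound.

Fix a wall $W_0$. Let $s_j=\sup_{U\ge W_0}\|\partial_\mu^j\rho_U\|_\infty$, which is finite by Lemma 1.2.a. By (1.2), the derivatives $a_j=\partial^j_\mu\log F$ obey
$$a_1=(1+O(gs_1))|\omega|,\qquad|a_j|\lesssim gs_j|\omega|\quad(j\ge2).$$
Hence $s_1\lesssim1+gs_1$, and so $s_1\lesssim1$.

For $j\ge2$, $F^{-1}\partial_\mu^jF$ equals $a_j+a_1^j$ plus products of between $2$ and $j-1$ factors $a_i$ with $i<j$. The term $a_j$ contributes $O(gs_j)$ to $\partial_\mu^j\rho_U$, and this can be absorbed. By induction and Lemma A.1, $s_j\lesssim1$ for $j<n$, and
$$\partial_\mu^n\rho_U(X)=(1+O(g))\,\ell_n(U,X)+O(1)+O(gs_n). \tag{A.1}$$
In particular $s_n\lesssim B(t)$.

Together with Lemma 1.4.b, the same induction bounds every $s_j$ in terms of $j$ and $K$, independently of $W_0$. So $\rho_{W_L}(0)$ converges to $\rho$ with all derivatives on $(-1,\mu_c)$. Now (A.1), Fatou's lemma and Lemma A.1 give $\rho^{(n)}\asymp B(t)$ for small $t$. ∎

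*Proof of part (e).* Let $0<t\le g$, and let $\omega$ have length $\varepsilon\le\frac14$. If $v_\omega(Y)\ne0$, the lag from $\omega^+$ to $Y$ is at least $\frac34$. Apply (1.9) at $\mu_c$ to the background $v_\omega+t\le2g$, and use (2.13). For such $Y$ we obtain
$$G^\mu_{v_\omega}(\omega^+,Y)=C(\omega^+,Y)+O(g).$$
Insert this in the last assertion of Lemma 2.1, and let $\varepsilon\to0$ in $\Pi_\varepsilon$. We get
$$|\Pi+\Sigma|_y\lesssim g^2h(y)^3,\qquad\Sigma(dx\,d\tau)=v(x)\gamma^0(x)\,dx\,\delta_0(d\tau).$$
The formula for $\mu_c$ follows by letting $\lambda\to0$ in (2.4), since $\rho_c=\gamma^0(0)+O(g)$.

Set $E_1=(\Sigma(\mathbb X)\delta_0-\Sigma)C$, so that $|E_1|\lesssim gC(0,\cdot)$ pointwise. By Lemma B.1 and (2.11), $|m-E_1|_y\lesssim g^2f_\eta(y)$. Splitting $C$ as in (2.12) gives
$$\rho_c=\gamma^0(0)+(E_1C)(0)+O\big(g\varepsilon+g^2\varepsilon^{-d/\alpha}\big).$$
At equal times $C^{*2}=\sum_{j\ge1}jp_j$, so $(E_1C)(0)$ is the integral in (e). Take $\varepsilon=g^{\alpha/(d+\alpha)}$. ∎

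## B. Localization

**Lemma B.1.** *There is an $\eta>0$, depending only on $d$ and $\alpha$, with the following property. Let $\Pi$ be an $O(d)$ invariant signed measure on $\mathbb X$ with $|\Pi|_y\le h(y)^3$. Then $E=(\Pi-\Pi(\mathbb X)\delta_0)C$ obeys*
$$|E|_y\lesssim\langle y\rangle^{-d-\eta},\qquad\hat\Pi=\Pi(\mathbb X)+\mathcal L\hat E.$$

*Proof.* Put $\eta_0=2(d-2\alpha)>0$, so that $h(y)^3\asymp\langle y\rangle^{-d-\alpha-\eta_0}$. Choose $0<\eta<\min\{\alpha,\eta_0\}$. If $\alpha<2$, also require $\eta<2-\alpha$.

By Lemma C.1, $C(0,\cdot)-\mathcal R$ has mass $\lesssim\langle y\rangle^{-d-\alpha}$ near $y$. Its contribution to $E$ therefore has the required bound. It remains to estimate
$$\int\Pi(dX)\big[\mathcal R(y-x)-\mathcal R(y)\big].$$
This function is locally integrable, so we may assume that $|y|$ is large. After averaging $y$ over a unit ball, the region $|x|>|y|/2$ contributes $\lesssim|y|^{-d-\eta_0}$.

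If $\alpha=2$, the region $|x|\le|y|/2$ contributes zero, by the mean value property. If $\alpha<2$, the linear Taylor term vanishes by symmetry. That region then contributes at most
$$c|y|^{\alpha-d-2}\int_{|x|\le|y|/2}|x|^2\,|\Pi|(dX)\lesssim|y|^{-d-\eta}.$$

Finally, $(\Pi-\Pi(\mathbb X)\delta_0)C_1=E-EC_1$, where $C_1$ is $C_\theta$ at $\theta=1$. The Fourier transform of this identity is the last claim. ∎

## C. Free Kernels and Bounds

We use the standard heat kernel estimates
$$p_s(x)\lesssim\frac{s}{(s^{1/\alpha}+|x|)^{d+\alpha}},\qquad|\partial_s^2p_s(x)|\lesssim\frac1{(s^{1/\alpha}+|x|)^{d+2\alpha}},$$
and $p_s(x)\gtrsim s^{-d/\alpha}$ for $|x|\le s^{1/\alpha}$. In the next lemma, kernels are evaluated at $(X,Y)$ and functions at $x-y$.

**Lemma C.1.**

*(a) We have $h\lesssim C\le S+ch$. If $|x-y|\ge1$, or if the lag is at least $\frac12$, then $C\lesssim h$. At fixed times, the integral of $C$ over a unit ball in either variable is $\lesssim h$.*

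*(b) For $0<\varepsilon\le1$, $CS_\varepsilon=S_\varepsilon C\le\varepsilon C$ and $C-S_\varepsilon\lesssim\varepsilon^{-d/\alpha}h$. If $r\ge1$, $|x-y|\le r$ and $\theta=r^{-\alpha}$, then $C\lesssim C_\theta$.*

*(c) If $j\alpha<d$, then $C^{*j}\lesssim S+\langle x-y\rangle^{j\alpha-d}$.*

*(d) If $|x-y|\ge1$, then $S+|C-\mathcal R|\lesssim|x-y|^{-d-\alpha}$.*

*Proof.* With $\ell$ running over the admissible lengths,
$$C^{*j}=\sum_\ell\frac{\ell^{j-1}}{(j-1)!}p_\ell,\qquad CS_\varepsilon=\sum_\ell\min\{\ell,\varepsilon\}\,p_\ell,$$
and $S=p_\tau$, where $\tau$ is the lag. The upper bounds in (a)–(c) follow by summing the heat kernel bound and using $\int p_\tau=1$.

For the lower bounds on $C$ and $C_\theta$, keep the term $\ell=\tau$ and the terms with $\langle x-y\rangle^\alpha\le\ell\le3\langle x-y\rangle^\alpha$.

For (d), the midpoint rule bounds $|C-\mathcal R|$ by a multiple of $\sup_{s\le2}p_s+\int_0^\infty|\partial_s^2p_s|\,ds$. ∎

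**Lemma C.2.** *For $f(x)=\langle x\rangle^{-d-a}$ with $a>0$ fixed, $f*f\lesssim f$ and $f*h\lesssim h$. This applies in particular to $h^2$. Moreover*
$$h(x)h(y)\lesssim h(x+y)\big[h(x)+h(y)\big], \tag{C.1}$$
$$\int h(z-x)\,h(z-x')\,h(z-y)^2\,dz\lesssim h(x-y)\,h(x'-y), \tag{C.2}$$
$$\int C(X,Z)\,h(z-y)\,C(Z,X')\,dZ\lesssim C(X,X'). \tag{C.3}$$

*Proof.* The convolution bounds follow by splitting the integral according to which factor has the larger argument. Similarly, (C.1) holds because $\max\{|x|,|y|\}\ge|x+y|/2$. Inequality (C.2) follows from Cauchy–Schwarz and $h^2*h^2\lesssim h^2$.

In (C.3), use $C\le S+ch$. The terms containing $S$ are bounded by means of $CS=SC\le C$. The remaining term is bounded by (C.1) and $h\in L^2$. ∎

## D. Notation

| Notation | Definition | Comments |
|---|---|---|
| $\gamma^0$, $\mathcal R$ | before the Theorem | critical ideal gas, Riesz kernel |
| $C^U_\theta$, $S_\varepsilon$ | §1 | free kernel, short path part of $C$ |
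| $\nu_y$, $h_y$, $\lvert m\rvert_y$ | §1 | local average, its potential, local mass |
| $F$, $G_U$, $\rho_U$, $\kappa_U$ | Definition 1.1 | weight, Green function, density, rate |
| $u$, $k$, $\sigma$ | Definition 1.3 | occupation, killing, source |
| $\mathsf H(a)$, $K$ | Definition 1.3 | bootstrap hypothesis, weighted susceptibility |
| $D$, $w$, $\bar w$ | before Lemma 1.5 | free depletion |
| $\Pi$, $E$, $-\lambda$ | Lemma 2.2 | self energy, its derivative part, renormalized chemical potential |

## References

[1] T. Balaban, J. Feldman, H. Knörrer and E. Trubowitz. The Small Field Parabolic Flow for Bosonic Many-body Models: Part 2 — Fluctuation Integral and Renormalization. arXiv preprint, 2016.

[2] E. Bolthausen, R. van der Hofstad and G. Kozma. Lace expansion for dummies. *Ann. Inst. H. Poincaré Probab. Statist.* 54, 2018.

[3] E. Bolthausen, W. König and C. Mukherjee. Self-repellent Brownian bridges in an interacting Bose gas. arXiv:2405.08753.

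[4] D. Brydges, T. Helmuth and M. Holmes. The continuous-time lace expansion. arXiv:1905.09605.

[5] D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. *Commun. Math. Phys.* 97, 1985.

[6] H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

[7] F. Dyson, E. Lieb and B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. *J. Stat. Phys.* 18, 1978.

[8] A. Fetter and J. Walecka. *Quantum Theory of Many-Particle Systems.* McGraw-Hill, 1971.

[9] J. Ginibre. Some applications of functional integration in statistical mechanics. In *Statistical Mechanics and Quantum Field Theory*, Les Houches 1970. Gordon and Breach, 1971.

[10] M. Michelen and W. Perkins. Analyticity for classical gasses via recursion. *Commun. Math. Phys.* 399, 2023.

[11] P. T. Nam, T. T. Nguyen, I. Stuhl and Y. Suhov. A refined upper bound on the critical temperature for dilute Bose gases. arXiv:2611.21916.

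[12] OpenAI. Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprint, github.com/openai/math, 2026.

[13] A. Sakai. Application of the lace expansion to the $\varphi^4$ model. arXiv:1403.5714.

[14] R. Seiringer and D. Ueltschi. Rigorous upper bound on the critical temperature of dilute Bose gases. *Phys. Rev. B* 80, 014502, 2009.

[15] D. Weitz. Counting independent sets up to the tree threshold. *Proceedings of STOC*, 2006.
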